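\documentclass[aps,prb,onecolumn,notitlepage,amsmath,amssymb]{revtex4-1}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{Localization transition in one dimension with power-law hopping:\\ a proof at every disorder strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A chain with random fields and independent random hoppings decaying as $|x-y|^{-\alpha}$ is expected to have a localization transition at $\alpha=1$, whatever the strength of the disorder. Here, we prove this for Gaussian couplings. For $1/2<\alpha<1$, the spectrum is purely absolutely continuous and the local level statistics are those of the Gaussian orthogonal ensemble. For $\alpha>1$, the spectrum is pure point and the statistics are Poisson. At $\alpha=1$ there is no normalizable eigenstate. The results hold at all energies, and require neither a large bandwidth nor a weak hopping. They follow from a two-sided bound on the number of resonances and from two renormalization schemes with controlled errors, one for each phase.
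\end{abstract}

\maketitle

\section{Introduction}

A random potential can stop a quantum particle from propagating.\cite{Anderson} In one dimension, with short-range hopping, any amount of disorder is enough, and there is no transition to a metal.\cite{EversMirlin} Hoppings that decay as a power $\alpha$ of the distance change this picture. Levitov's count of resonances\cite{Levitov} and the $\sigma$-model analysis of Mirlin \emph{et al.}\cite{Mirlin} predict that the power-law banded random matrix (PBRM) model has extended states for $\alpha<1$ and localized states for $\alpha>1$, with multifractal states at $\alpha=1$.\cite{MirlinEvers}

Quito, Titum, Pekker and Refael\cite{Quito} studied this phase diagram with Wegner's flow equations and a strong-bond renormalization group (RG). They found that the transition occurs at $\alpha=1$ for all energies and all disorder strengths, and they described the whole window $1/2<\alpha<1$ as critical, with intermediate level statistics. Their scheme neglects the regeneration of decimated bonds, and is supported by numerics. Related flows of two-site rotations have since been used for other localization transitions.\cite{Vanoni}

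The rigorous results concern neighboring problems. Fan, Yang and Yin\cite{FYY} proved lower bounds on localization lengths, and Wigner-Dyson statistics in the extended regime, for complex PBRMs. For $\alpha>1/2$ they need a bandwidth that grows as a power of the system size. For deterministic hoppings with $\alpha>1$, Aizenman and Molchanov\cite{AM} proved localization at strong disorder. At arbitrary disorder, localization for the hopping $|x-y|^{-\alpha}$ was obtained for $\alpha>8$ by Jak\v{s}i\'c and Molchanov,\cite{JM} and recently for $\alpha>3/2$ by Jiang and Shi.\cite{JS1} The same authors conjecture that at $\alpha=1$ localization can fail even at arbitrarily strong disorder.\cite{JS2} For the hierarchical version of the PBRM, von Soosten and Warzel proved localization and Poisson statistics for $\alpha>1$.\cite{vSW1} They also proved continuous spectrum and Wigner-Dyson statistics for $1/2<\alpha<3/4$, assuming a positive density of states, and left $3/4\le\alpha<1$ open.\cite{vSW2} The recently announced results on the Anderson model in two and more dimensions\cite{OpenAI} concern nearest-neighbor hopping.

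In this paper we treat the PBRM itself, with couplings that are arbitrary and do not depend on the system size. We prove that the transition is at $\alpha=1$, and we determine the spectral type and the local level statistics on both sides. In particular, at the scale of the level spacing the statistics for $1/2<\alpha<1$ are not intermediate. They converge to those of the Gaussian orthogonal ensemble (GOE), as the metallic picture of Ref.~\onlinecite{Mirlin} suggests. We also settle the conjecture of Ref.~\onlinecite{JS2} in one dimension.

The plan of the paper is the following. Section~\ref{sec:model} defines the model and states the result. In Section~\ref{sec:count}, we bound the number of resonances from above and below. Section~\ref{sec:loc} sets up an RG from short to long distances for $\alpha>1$. Section~\ref{sec:deloc} sets up an RG in the opposite direction for $\alpha<1$, and treats the critical point. The level statistics are obtained in Section~\ref{sec:levels}. The spectral criteria and the two elementary RG steps are proved in the appendices.

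\section{The model and its phase diagram}\label{sec:model}

We consider non-interacting particles on a chain,
\begin{equation}
H=\sum_x h_x c_x^\dagger c_x+\sum_{x\ne y}J_{xy}c_x^\dagger c_y .
\end{equation}
The fields $h_x$ and the hoppings $J_{xy}=J_{yx}$ are independent, real, centered Gaussian variables, with standard deviations $w$ and $\sigma_{xy}=b|x-y|^{-\alpha}$. We identify $H$ with its single-particle matrix and write $H_\Lambda$ for its restriction to a set of sites $\Lambda$. We take $\alpha>1/2$, which is the range where the infinite chain defines a self-adjoint operator (Appendix~\ref{app:spec}). Given an energy $E$ and a local density of states $\varrho_N$, the unfolded levels of an $N$-site chain are $\xi_n=N\varrho_N(E_n-E)$, where $E_n$ are its eigenvalues.

\medskip\noindent\textbf{Theorem.} \emph{Let $w>0$ and $b>0$ be arbitrary.}

\emph{(a) The delocalized phase: If $1/2<\alpha<1$, the spectrum of $H$ is almost surely purely absolutely continuous. For every $E$ there are random $\varrho_N$, bounded above and below by positive constants, such that all correlation functions of the $\xi_n$ converge weakly to those of the bulk GOE.}

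\emph{(b) The critical point: If $\alpha=1$, then $H$ almost surely has no eigenvalue.}

\emph{(c) The localized phase: If $\alpha>1$, the spectrum of $H$ is almost surely pure point, and each eigenfunction obeys $\sum_{|x|>L}|\psi(x)|^2=O(L^{-\gamma})$ for all $\gamma<\alpha-1$. For every $E$ there are deterministic $\varrho_N$, bounded above and below by positive constants, such that the $\xi_n$ converge in law to a Poisson process of unit density.}
\medskip

The usual heuristic for the threshold is that a site resonates with about $\sum_y\sigma_{xy}$ others, and that this sum converges only for $\alpha>1$.\cite{Levitov} That count is made with bare sites, so it is uncontrolled once the sites hybridize. We will count resonances with the exact Green function.

\emph{Notation}: $\|\cdot\|$, $\|\cdot\|_2$ and $\|\cdot\|_1$ are the operator, Hilbert-Schmidt and trace norms, and $\im A=(A-A^\dagger)/2i$. The state on site $x$ is $\delta_x$, and $1_B$ projects on a set $B$. Positive constants $c,C,\kappa$ may change from line to line and never depend on lengths. For nonnegative random variables we write
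\begin{equation}
F\preceq F'\quad\text{if}\quad \Pb(F>\lambda F')\le C\lambda^{-\kappa}\ \text{ for all }\lambda\ge1 .
\end{equation}
This relation is transitive and is preserved by finite sums and products. We call a real symmetric matrix with independent centered entries \emph{admissible} if its fields are Gaussian with variances in $[w^2/2,w^2]$ and its hoppings have variances at most $\sigma_{xy}^2$.

\section{Counting resonances}\label{sec:count}

\subsection{Building block: Single-site average}

Let $\Lambda$ be finite, let $U$ be a deterministic diagonal matrix with $\im U\ge0$, and set $G=(H_\Lambda-U)^{-1}$. The Ward identity reads $\im G=G^\dagger(\im U)G$. Eliminating all sites but $x$ gives
\begin{equation}
G_{xx}=\frac1{h_x-\zeta_x},\qquad \zeta_x=U_x+J_x^{T}G^{(x)}J_x ,\label{eq:schur}
\end{equation}
where $G^{(x)}$ is the Green function without site $x$, and $J_x=(J_{xy})_{y\neq x}$. The number $\zeta_x$ does not involve $h_x$, and $\im\zeta_x\ge\im U_x$. Hence $\int\im G_{xx}\,dh_x=\pi$ whenever $\im U_x>0$. This is the basis of Wegner's bounds on the density of states.\cite{Wegner}

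For a diagonal weight $D\ge0$ we define
\begin{equation}
A=D^{1/2}GD^{1/2},\qquad \tilde A=D^{1/2}(H_\Lambda-U-iD)^{-1}D^{1/2}=(1-iA)^{-1}A,\qquad X=\Tr\im\tilde A .
\end{equation}
Without hopping, and for $U=E$, the variable $X$ is a smooth count of the sites with $|h_x-E|\lesssim D_x$. Since $\im A\ge0$, we have $\|(1-iA)^{-1}\|\le1$. The Ward identity and the expansion $\tilde A=A+iA(1-iA)^{-1}A$ then give
\begin{equation}
\tilde A^\dagger\tilde A\le\im\tilde A,\qquad \|\tilde A\|\le1,\qquad X\le\Tr\im A+\|A\|_2^2 .\label{eq:X}
\end{equation}

\medskip\noindent\textbf{Lemma 1.} \emph{Suppose that each $h_x$, given all the other entries, has a density bounded by $\bar\rho$. Let $n(s)$ be the number of singular values of $A$ above $s$. Then, for a second weight $D'$ and $0<p<1$,}
\begin{align}
&\Ex\,n(s)\le C\sum_x\min(1,D_x/s),\label{eq:ns}\\
&\Pb\left(\|D^{1/2}GD'^{1/2}\|_2>\lambda\sqrt{\Tr D\,\Tr D'}\right)\le C/\lambda,\label{eq:HS}\\
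&\Pb(\|A\|_1>\lambda)\le C\lambda^{-p}\Tr D^p .\label{eq:trace}
\end{align}
\emph{The constants depend only on $\bar\rho$ and $p$. In particular, the bounds hold for any fixed values of the hoppings.}
\medskip

\emph{Proof}: By rescaling $D$, take $s=1$. If $\|Af\|>\|f\|$, then $f'=(1-iA)f$ satisfies $\|\tilde Af'\|=\|Af\|>\|f'\|/2$. Therefore $n(1)\le4\|\tilde A\|_2^2\le4X$, and the single-site average gives $\Ex X\le\pi\bar\rho\Tr D$. Setting one $D_x$ to zero changes $A$ by rank at most two. Doing this first for all $D_x>1$ proves Eq.~(\ref{eq:ns}).

It follows that $\Pb(\|A\|>\lambda)\le C\sum_x\min(1,D_x/\lambda)$. When $\|A\|\le\lambda$, we have
\begin{equation}
\|A\|_2^2=\int_0^\lambda2s\,n(s)\,ds,\qquad \|A\|_1=\int_0^\lambda n(s)\,ds .\label{eq:layer}
\end{equation}
Markov's inequality now gives Eq.~(\ref{eq:HS}) for $D'=D$ and, using $\min(1,u)\le u^p$, Eq.~(\ref{eq:trace}). For $D'\ne D$, apply the former case to the weight $D/\Tr D+D'/\Tr D'$. $\square$

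\subsection{$N$-site problem: Two-sided bound}

On the delocalized side we also need to know that resonances are present in nearly every sample.

\medskip\noindent\textbf{Lemma 2.} \emph{Let $\alpha>1/2$, let $H_\Lambda$ be admissible, and let $U=z$, with $\im z+D_x>0$ for all $x$. Then}
\begin{equation}
\Ex\,e^{-X}\le e^{-c\Tr D},\qquad \Ex\,e^{X}\le e^{C\Tr D},\label{eq:twosided}
\end{equation}
\emph{where $c$ and $C$ depend only on $\alpha,w,b$ and on upper bounds for $|z|$ and $\|D\|$. Thus $\frac c2\Tr D\le X\le2C\Tr D$, except with probability $2e^{-c\Tr D/2}$.}
\medskip

The upper bound is due, in essence, to von Soosten and Warzel,\cite{vSW2} who also differentiate an exponential moment. The lower bound, at all scales, is the estimate that was missing in their work for $\alpha\ge3/4$.

\emph{Proof}: A change of $H_\Lambda$ of rank $r$ changes $\tilde A$ by a matrix of rank at most $r$ and norm at most $2$. Hence $X$ varies by at most $2$ when one field is changed, and by at most $4$ when a whole row and column are changed.

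For $|\lambda|\le1$, let $\Pb_\lambda$ be the law reweighted by $e^{\lambda X}/\Ex e^{\lambda X}$. Under $\Pb_\lambda$, the density of $h_x$ given all other entries is within a factor $e^{\pm2}$ of the original one. Likewise, the law of row $x$ given the rest is at most $e^4$ times the original law. We show that
\begin{equation}
c\le\Ex_\lambda\im R_{xx}\le C,\qquad R=(H_\Lambda-z-iD)^{-1}.\label{eq:tilt}
\end{equation}
The upper bound is the single-site average.

For the lower bound, use Eq.~(\ref{eq:schur}) for $R$, and let $S$ be the diagonal matrix with entries $\sigma_{xy}$, $y\ne x$. Expanding $SR^{(x)}S$ in singular vectors and averaging over row $x$, we find
\begin{equation}
\Ex_\lambda\left[\,|J_x^TR^{(x)}J_x|\ \big|\ \text{entries outside row and column }x\right]\le e^4\|SR^{(x)}S\|_1 .
\end{equation}
Lemma 1 applies under $\Pb_\lambda$, and $\Tr S^{2p}\le C$ for $1/(2\alpha)<p<1$. By Eq.~(\ref{eq:trace}), there is therefore a constant $K$ with $\Pb_\lambda(|\zeta_x|\le K)\ge1/2$. When $|\zeta_x|\le K$, the integral of $\im(h-\zeta_x)^{-1}$ over $|h|\le2K$ is at least $\pi/2$. The conditional density of $h_x$ is bounded below on that interval, which proves Eq.~(\ref{eq:tilt}).

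Thus $\partial_\lambda\ln\Ex e^{\lambda X}=\Ex_\lambda X$ lies between $c\Tr D$ and $C\Tr D$. Integrating from $0$ to $\pm1$ gives Eq.~(\ref{eq:twosided}). $\square$

\section{RG for the localized phase}\label{sec:loc}

\subsection{Joining segments}

Let $\alpha>1$ and fix a real $E$. All constants in this section are independent of $E$. Choose $1<\beta<\alpha$ and set $\delta=(\beta-1)/2$. A \emph{cut} $\partial$ is a set of one or two half-integers, and we attach to it the diagonal weight
\begin{equation}
W_\partial(x)=\dist(x,\partial)^{-\beta/2}.
\end{equation}
If $G=(H_\Lambda-E)^{-1}$ and $d=1+\dist(\Lambda,\partial)$, Lemma 1 gives, even for fixed hoppings,
\begin{equation}
\|W_\partial GW_{\partial'}\|_2\preceq d^{-\delta},\qquad \|GW_\partial\|_2\preceq|\Lambda|^{1/2}d^{-\delta},\qquad \|W_\partial GW_\partial\|_1\preceq1 .\label{eq:apriori}
\end{equation}
The elementary RG step restores all the bonds across a cut at once.

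\medskip\noindent\textbf{Lemma 3.} \emph{Let $\Lambda$ be a finite interval, and let $G_0$ be its Green function with all bonds that pass over a point of $\partial$ removed. For deterministic matrices $P,Q$, put $\Delta=\|P(G-G_0)Q\|_2$, $p=\|PG_0W_\partial\|_2$ and $q=\|W_\partial G_0Q\|_2$.}

\emph{(i) We have $\Delta\preceq pq$ and $|\Tr(G-G_0)|\preceq\|G_0W_\partial\|_2^2$, uniformly in $\Lambda,\partial,P,Q$.}

\emph{(ii) For each $\epsilon>0$ there are $R$ and $u_0>0$ with the following property. Fix all bonds of length at most $R$, and suppose that those among them which cross $\partial$ have modulus at most $u_0$. Then $\Delta\le\epsilon pq$ with conditional probability at least $1-\epsilon$.}
\medskip

The proof is in Appendix~\ref{app:join}. We call a cut as in (ii) a \emph{weak link}. The use of rare barriers goes back to Simon and Spencer,\cite{SimonSpencer} and was extended to long-range hopping in Refs.~\onlinecite{JM,JS1}. The latter also factorizes the coupling across a cut, which is trace class there. For random hoppings with $\alpha\le3/2$ it is not, and Lemma 3 relies instead on the hoppings being independent and centered.

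\subsection{Flow of the end-to-end coupling}

For a segment of $L$ sites with half-integer ends $a$ and $a'$, the running coupling is $T=\|W_aGW_{a'}\|_2$. We now show that
\begin{equation}
T\preceq L^{-\delta}.\label{eq:T}
\end{equation}

\emph{Initial scale}: Fix $\epsilon$, and place cuts a distance $R$ apart in the middle third of the segment. They are weak links independently, each with a positive probability that does not depend on $L$. With probability tending to one, at least one of them is weak. Let $a''$ be the first. This choice depends only on bonds of length at most $R$, so Lemma 3(ii) gives
\begin{equation}
T\le\|W_aG_0W_{a'}\|_2+\epsilon\,\|W_aG_0W_{a''}\|_2\,\|W_{a''}G_0W_{a'}\|_2
\end{equation}
with probability at least $1-\epsilon-o(1)$. Each of the two pieces is far from either $a$ or $a'$. By Eq.~(\ref{eq:apriori}), the first term is thus $\preceq L^{-\delta}$, while the other two norms are $\preceq1$. Since $\epsilon$ is arbitrary, $T\to0$ in probability, uniformly in $E$.

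\emph{Iteration}: Now cut at the midpoint. The halves have lengths $L_1,L_2$ and independent couplings $T_1,T_2$. Put $t_j=\min(1,T_j)$, so that $T_j\preceq t_j$ by Eq.~(\ref{eq:apriori}). Lemma 3(i) gives
\begin{equation}
T\preceq L^{-\delta}+(T_1+L^{-\delta})(T_2+L^{-\delta})\preceq L^{-\delta}+t_1t_2 .
\end{equation}
This means that $T\le Z(L^{-\delta}+t_1t_2)$, with $\Ex Z^{3s}\le C$ for some $0<s<\min(1,1/\delta)$. Define $m(L)=\sup_E\Ex\min(1,T)^s$. H\"older's inequality, the independence of the halves and $t_j\le1$ yield
\begin{equation}
m(L)\le CL^{-s\delta}+C\,[m(L_1)m(L_2)]^{2/3}.
\end{equation}
We already know that $m(L)\to0$. For large $L$, the last term is therefore at most $\frac18\max_jm(L_j)$. Since $L_j\ge L/3$ and $3^{s\delta}/8<1$, induction gives $m(L)\le CL^{-s\delta}$. Together with $T\preceq\min(1,T)$, this proves Eq.~(\ref{eq:T}).

\subsection{Localization of the eigenfunctions}

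Let $\Lambda_k=[-2^k,2^k]$, let $W_k$ be the weight of the cut $\{\pm(2^k+\frac12)\}$, and set
\begin{equation}
\phi_k=(H_{\Lambda_k}-E)^{-1}\delta_0,\qquad a_k=2^{k/2}\|W_k\phi_k\| .
\end{equation}
We apply Lemma 3(i) to $\Lambda_{k+1}$, cut at the ends of $\Lambda_k$, with $Q=\delta_0$. Then $G_0\delta_0=\phi_k$. We have $\|G_0W_k\|_2\preceq2^{k/2}$ and $\|W_{k+1}\phi_k\|\le2^{-k\beta/2}\|\phi_k\|$. Moreover $\|W_{k+1}G_0W_k\|_2\preceq2^{-k\delta}$, by Eq.~(\ref{eq:T}) for the two outer pieces and Eq.~(\ref{eq:apriori}) for the inner one. The choices $P=1$ and $P=W_{k+1}$ thus give
\begin{equation}
\|\phi_{k+1}-\phi_k\|\preceq a_k,\qquad a_{k+1}\preceq2^{-k\delta}(\|\phi_k\|+a_k).
\end{equation}

Fix $0<\epsilon<\delta/2$. By the Borel-Cantelli lemma, almost surely both relations hold for all large $k$ as ordinary inequalities with an extra factor $2^{\epsilon k}$. The combination $y_k=\|\phi_k\|+2^{\epsilon k}a_k$ then obeys $y_{k+1}\le(1+2^\epsilon2^{-(\delta-2\epsilon)k})y_k$, so it stays bounded. Consequently $\phi_k$ converges in norm to a vector $\phi$, and
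\begin{equation}
\sum_{|x|>2^k}|\phi(x)|^2\le\|\phi-\phi_k\|^2=O\big(2^{-2(\delta-2\epsilon)k}\big).
\end{equation}
The exponent $2(\delta-2\epsilon)$ can be taken arbitrarily close to $\alpha-1$. Passing to the limit in $\phi_k=(H_{\Lambda_k}-E-i)^{-1}(\delta_0-i\phi_k)$ shows that $\phi$ lies in the domain of $H$ and solves $(H-E)\phi=\delta_0$. Criterion (iii) of Appendix~\ref{app:spec} now gives the spectral statement in part (c) of the Theorem.

\section{RG for the delocalized phase}\label{sec:deloc}

\subsection{Trading hoppings for level broadening}

Let $1/2<\alpha<1$ and $\theta=(1-\alpha)/2$. Fix $z=E+i\eta_0$, with $0<\eta_0\le1$, and a finite set $\Lambda$. No constant below depends on $\eta_0$ or $\Lambda$. Take nested intervals $B\subset B'\subset\Lambda$, of lengths $L$ and $L'$, and add a complex potential $\zeta$ on the larger one:
\begin{equation}
\cG(\zeta)=1_{B'}(H_\Lambda-z-\zeta1_{B'})^{-1}1_{B'},\qquad \nu(\zeta)=\|1_B\cG(\zeta)1_B\| .
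\end{equation}
One may think of $1/\nu$ as the smallest level width seen from $B$. Eliminating the sites outside $B'$ gives $\cG(\zeta)=(\mathcal H-\zeta)^{-1}$, where $\mathcal H$ is complex symmetric and $\im\mathcal H<0$. Hence, for $\im\zeta>0$,
\begin{equation}
\cG^\dagger\cG\le\frac{\im\cG}{\im\zeta},\qquad \|\cG\|\le\frac1{\im\zeta},\qquad \|\cG1_B\|^2=\|1_B\cG\|^2\le\frac{\nu(\zeta)}{\im\zeta}.\label{eq:ward}
\end{equation}

The RG step has two parts. First, if the levels in $B'$ already have width $\eta$, an artificial broadening $\eta$ costs only a constant. Indeed, the identity $\cG(0)=\cG(i\eta)-i\eta\,\cG(i\eta)[1-i\eta\,\cG(0)]\cG(i\eta)$ and Eq.~(\ref{eq:ward}) show that
\begin{equation}
\|\cG(0)\|\le1/\eta\quad\Longrightarrow\quad\nu(0)\le3\nu(i\eta).\label{eq:insert}
\end{equation}
Second, a small part of the hoppings in $B'$ can be exchanged for a larger broadening.

\medskip\noindent\textbf{Lemma 4.} \emph{Let $H=\hat H+V$, where $H$ and $\hat H$ are admissible and $V$ is an independent GOE matrix on $B'$, with $\Ex V_{xy}^2=(1+\delta_{xy})t/L'$. Suppose that $L'^{\theta-1}\le\eta\le t\le1$ and that $M=t/\eta\le L'\eta$. Then, for each $\epsilon>0$, with probability at least $1-CL'^{-\kappa}$,}
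\begin{equation}
\nu(i\eta)\le L'^{\epsilon}\left[\hat\nu(it)+\frac{ML}{L'\eta}\right].\label{eq:trade}
\end{equation}
\emph{Here $\hat\nu$ refers to $\hat H$, and $C,\kappa$ may depend on $\epsilon$.}
\medskip

The proof is in Appendix~\ref{app:trade}. That a GOE component lifts the energy into the complex plane is the content of Pastur's equation,\cite{Pastur} and it was used scale by scale in Ref.~\onlinecite{vSW2}. The role of Eq.~(\ref{eq:insert}) is to let each scale pass a single norm bound to the next, so that the scales can be estimated separately.

\subsection{Flow of the level width}

Let $L$ be large, $L'=\lceil L^{1/(1-\theta)}\rceil$ and $\eta=L'^{\theta-1}$. Fix an integer $n>2/\theta$ and put $M=L'^{\theta/n}$. We split off from $H$ a sum of $n$ independent GOE matrices on $B'$, with $t_j=\eta M^j$, $j=1,\dots,n$. The largest is $t_n=L'^{2\theta-1}=L'^{-\alpha}$. The variance removed from each entry is then at most
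\begin{equation}
2nL'^{-1-\alpha}\ll b^2L'^{-2\alpha}.
\end{equation}
This is where $\alpha<1$ is used: the splitting is possible, and it leaves admissible matrices at every stage.

We apply Eq.~(\ref{eq:trade}) $n$ times, with $\epsilon=\theta^2/4n$, and finish with $\hat\nu(it_n)\le1/t_n$. Since $L/L'\le L'^{-\theta}$ and $M\le L'^{\theta^2/2}$, we get
\begin{equation}
\nu(i\eta)\le CL'^{\theta^2/4}ML'^{1-2\theta}\le CL'^{(1-\theta)^2-\theta^2/4}\le\tfrac13L^{1-\theta},\label{eq:gain}
\end{equation}
except with probability $CL^{-\kappa}$. Write $G_B=1_B(H_\Lambda-z)^{-1}1_B$. By Eqs.~(\ref{eq:insert}) and (\ref{eq:gain}), outside the same exceptional event,
\begin{equation}
\|G_{B'}\|\le L'^{1-\theta}\quad\Longrightarrow\quad\|G_B\|\le L^{1-\theta}.\label{eq:step}
\end{equation}

Now take $B_k=[1,L_k]$, with $L_0=L$ and $L_{k+1}=\lceil L_k^{1/(1-\theta)}\rceil$. The bound $\|G_{B_k}\|\le L_k^{1-\theta}$ is automatic once $L_k^{1-\theta}\ge1/\eta_0$. Let $\Lambda$ contain such an interval, and run Eq.~(\ref{eq:step}) downwards from it. The exceptional probabilities are summable, so for $B=[1,L]$
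\begin{equation}
\Pb\left(\|G_B\|>L^{1-\theta}\right)\le CL^{-\kappa},\label{eq:width}
\end{equation}
however small $\eta_0$ is.

\subsection{Extended states}

Equation~(\ref{eq:width}) excludes sharp resonances, while Lemma 2 says that resonances exist. Together they force $G_B$ to have an imaginary part. By Eqs.~(\ref{eq:ns}) and (\ref{eq:layer}), the expectation of $\|G_B\|_2^2$ on the event $\|G_B\|\le L^{1-\theta}$ is at most $CL^{2-\theta}$. Thus $\|G_B\|_2^2\le L^{2-3\theta/4}$, except with probability $CL^{-\kappa}$. For the weight $D=L^{\theta/2-1}1_B$ this reads $\|A\|_2^2\le L^{\theta/4}$, whereas Lemma 2 gives $X\ge cL^{\theta/2}$. From Eq.~(\ref{eq:X}) we conclude that
\begin{equation}
\Pb(\Tr\im G_B<cL)\le CL^{-\kappa}.\label{eq:imG}
\end{equation}

Let $H'$ be the infinite chain with site $0$ removed, and $G'$ its Green function. Letting $\Lambda$ increase to $\mathbb Z\setminus\{0\}$ at fixed $\eta_0$, we see that Eq.~(\ref{eq:imG}) holds for $G'$. The self-energy of site $0$ is $\Sigma=J_0^TG'J_0$, where $J_0$ is independent of $G'$. Any nonnegative quadratic form $\mathcal Q$ in independent centered Gaussian or uniform variables, with $0<\Ex\mathcal Q<\infty$, obeys the Carbery-Wright inequality\cite{CW}
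\begin{equation}
\Pb(\mathcal Q\le\epsilon\,\Ex\mathcal Q)\le C\sqrt\epsilon ,\label{eq:CW}
\end{equation}
with an absolute constant $C$. The average of $\im\Sigma$ over $J_0$ is $\sum_y\sigma_{0y}^2\im G'_{yy}\ge b^2L^{-2\alpha}\Tr\im G'_B$. Therefore
\begin{equation}
\sup_{0<\eta_0\le1}\Pb\left(\im\Sigma(E+i\eta_0)\le\epsilon\right)\le CL^{-\kappa}+C\sqrt{\epsilon L^{2\alpha-1}} .
\end{equation}
Taking $\epsilon\to0$ and then $L\to\infty$, Fatou's lemma shows that $\im\Sigma(E+i\eta_0)\to0$ has probability zero. By criterion (i) of Appendix~\ref{app:spec}, the spectrum is purely absolutely continuous.

\subsection{The critical point}

At $\alpha=1$ the splitting above is no longer available, but Lemma 2 makes Levitov's count rigorous. Take $z=E+i/n$, and let $D_y=1/y$ for $1\le y\le n$ and $D_y=0$ otherwise. Define $A$ and $X$ with $G'$; Eq.~(\ref{eq:twosided}) survives the infinite-volume limit at fixed $z$. The average of $\|G'J_0\|^2$ over $J_0$ is
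\begin{equation}
\Gamma_n=\sum_y\sigma_{0y}^2\|G'\delta_y\|^2\ge b^2\sum_yD_y^2\|G'\delta_y\|^2 .
\end{equation}
From $2D_xD_y\le D_x^2+D_y^2$ we get $\|A\|_2^2\le\Gamma_n/b^2$. The Ward identity gives $\Tr\im A=n^{-1}\sum_yD_y\|G'\delta_y\|^2\le\Gamma_n/b^2$. By Eq.~(\ref{eq:X}) and Lemma 2,
\begin{equation}
\Gamma_n\ge\tfrac12b^2X\ge c\ln n ,
\end{equation}
with probability tending to one. By Eq.~(\ref{eq:CW}), $\|G'(E+i/n)J_0\|$ diverges in probability. It increases with $n$, so it diverges almost surely. Criterion (ii) of Appendix~\ref{app:spec} proves part (b).

This argument applies equally when $J_{xy}=b\,\mathcal T_{xy}$, with $|x-y|\mathcal T_{xy}$ independent and uniform on $[-1,1]$. By Fubini's theorem, there is then a single deterministic matrix with $|\mathcal T_{xy}|\le|x-y|^{-1}$ such that, for almost every $b>0$, the chain with Gaussian fields almost surely has no eigenvalue. Since $b$ can be arbitrarily small, this is the one-dimensional example conjectured in Ref.~\onlinecite{JS2}.

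\section{Level statistics}\label{sec:levels}

\subsection{Wigner-Dyson statistics for $\alpha<1$}

We use Theorem 2.2 of Landon, Sosoe and Yau.\cite{LSY} Let $\hat H$ be a fixed real symmetric $N\times N$ matrix with $\|\hat H\|\le N^C$, and let $\hat m(z)=N^{-1}\Tr(\hat H-z)^{-1}$. Suppose that
\begin{equation}
c\le\im\hat m(E'+i\eta)\le C\qquad\text{for }|E'-E|\le r,\quad g\le\eta\le10,\label{eq:regular}
\end{equation}
where $N^{\kappa-1}\le g\le N^{-\kappa}$ and $r\le N^{-\kappa}$. Let $V$ be a GOE matrix with variances $(1+\delta_{xy})t/N$, where $gN^\kappa\le t\le N^{-\kappa}r^2$. Unfold the levels of $\hat H+V$ with $\varrho_N=\pi^{-1}\im m_t(E+i0)$, where $m_t$ is the solution of $m_t(z)=\hat m(z+tm_t(z))$ with positive imaginary part. Their theorem states that each correlation function, integrated against a smooth function of compact support, equals its GOE value up to a negative power of $N$.

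We choose $t=N^{-\alpha}$, $g=N^{-(1+\alpha)/2}$ and $r=N^{-1/8}$. Since $t/N\ll b^2N^{-2\alpha}$, the $N$-site chain can be written as $\hat H+V$, with $\hat H$ admissible and independent of $V$. For $D=\eta$ and $z=E'$ we have $X=N\eta\im\hat m(E'+i\eta)$. Lemma 2 thus gives the bound in Eq.~(\ref{eq:regular}) at any given point, except with probability $2e^{-cNg}$. As $|\hat m'|\le\eta^{-2}$, a union bound over a grid of mesh $N^{-3}$ gives it on the whole domain. Also $\|\hat H\|\le N^2$, except with exponentially small probability. The exceptional samples contribute at most $CN^k$ times their probability to a $k$-point function, which is negligible.

It remains to bound $\varrho_N$. Put $\omega=z+tm_t(z)$ with $z=E+i\eta$. Since $|m_t|\le t^{-1/2}$,\cite{Biane} we have $|\omega-z|\ll r$. As $\eta$ decreases from $1$ to $0$, $\im\omega=\eta+t\im\hat m(\omega)$ cannot reach $g$, because at that point it would be at least $ct\gg g$. So $\omega$ stays in the domain of Eq.~(\ref{eq:regular}), and $c\le\pi\varrho_N\le C$. This completes part (a).

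\subsection{Poisson statistics for $\alpha>1$}

We follow Minami's strategy\cite{Minami} of cutting the chain into independent pieces. Take $\beta\le2$, so that $\delta\le1/2$. For a segment of at most $N$ sites with an end $a$, at any real energy,
\begin{equation}
\|GW_a\|_2\preceq N^{(1-\delta)/2}.\label{eq:edge}
\end{equation}
If the length is at most $\ell=\lceil\sqrt N\rceil$, this follows from Eq.~(\ref{eq:apriori}). Otherwise, cut at the point $a''$ a distance $\ell$ from $a$. Equations~(\ref{eq:apriori}) and (\ref{eq:T}) give $\|G_0W_a\|_2\preceq\ell^{1/2}+N^{1/2}\ell^{-\delta}$, $\|G_0W_{a''}\|_2\preceq N^{1/2}$ and $\|W_{a''}G_0W_a\|_2\preceq\ell^{-\delta}$. Lemma 3(i) then yields Eq.~(\ref{eq:edge}).

Let $f(z)$ be the change in $\Tr G(z)$ when such a segment is cut in two. By Lemma 3(i) and Eq.~(\ref{eq:edge}), there is $0<s<1$ with
\begin{equation}
\Ex|f(z)/N|^s\le CN^{-s\delta}\label{eq:cut}
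\end{equation}
for all real $z$. The function $f$ is rational, has only simple real poles, and vanishes at infinity. Hence $|f|^s$ is bounded by the Poisson integral of its boundary values, and Eq.~(\ref{eq:cut}) extends to $\im z>0$.

We now cut the chain, one cut at a time, into $k=\lfloor N^{s\delta/2}\rfloor$ pieces of nearly equal lengths $\ell_j$. By Eq.~(\ref{eq:cut}), the total change of $N^{-1}\Tr G(E+\zeta/N)$ tends to zero in probability for each $\zeta$ with $\im\zeta>0$. Its imaginary part is the change of a Lorentzian linear statistic of the points $N(E_n-E)$. Lorentzians span a dense subspace of $L^1$, and the mean densities are bounded. The cut and uncut chains therefore have the same limiting point processes.

The pieces are independent. Let $n_j$ count the levels of piece $j$ in an interval $I$ of length $O(1/N)$, so that $\Ex n_j=O(1/k)$. Minami's estimate, $\Ex\,n_j(n_j-1)\le C(\ell_j|I|)^2$, holds for arbitrary fixed hoppings.\cite{Minami,CGK} Its sum over $j$ is $O(1/k)$.

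Finally, let $\rho_\ell$ be the mean density of states per site of an $\ell$-site piece. The spatial average of the fields is an independent Gaussian shift of variance $w^2/\ell$, so $|\rho_\ell'|\le C\ell$. Thus $\rho_{\ell_j}$ is constant on $I$ up to $O(1/k)$. Equation~(\ref{eq:tilt}) at $\lambda=0$ gives $c\le\rho_\ell(E)\le C$. With $\varrho_N=\sum_j(\ell_j/N)\rho_{\ell_j}(E)$, the Poisson limit theorem for independent rare events completes part (c).

\section{Conclusions}

We have proved that the Gaussian PBRM model passes from purely absolutely continuous to pure point spectrum at $\alpha=1$, and from GOE to Poisson statistics, at all energies and all disorder strengths. This confirms the location of the transition found in Refs.~\onlinecite{Levitov,Mirlin,Quito}, and shows that the window $1/2<\alpha<1$ is metallic.

Several questions remain. At $\alpha=1$ we have excluded eigenvalues, but we have not shown that the spectrum is singular, nor derived the fractal dimensions or the critical statistics. For $\alpha<1$ we have not shown that the unfolding density $\varrho_N$ is self-averaging, although ratios of level spacings do not depend on it. Nor have we obtained the detailed eigenvector estimates that are known at large bandwidth.\cite{FYY} For $\alpha>1$, we do not expect our exponent for the eigenfunction tails to be optimal.

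\appendix

\section{The infinite chain and spectral criteria}\label{app:spec}

We first check that $H$ is essentially self-adjoint on finitely supported vectors, by a standard trace argument.\cite{Nelson} Its columns are almost surely square summable, since $\alpha>1/2$. Let $\Pi$ project on the orthogonal complement of the range of $H+i$. Let $H^R$ be the bounded operator that keeps only the entries with $|x-y|\le R$ and $|H_{xy}|\le R$. For a bounded, translation-covariant operator $O$ we have $\Ex\|O\delta_0\|^2=\Ex\|O^\dagger\delta_0\|^2$. Hence
\begin{equation}
\Ex\|\Pi\delta_0\|^2\le\Ex\|(H^R-i)\Pi\delta_0\|^2=\Ex\|\Pi(H^R+i)\delta_0\|^2\le\Ex\|(H^R-H)\delta_0\|^2\to0 .
\end{equation}
So $\Pi=0$, which suffices because $H$ is real. Decoupling site $0$ is a bounded perturbation, so the same conclusion holds for $H'$. It follows that the finite-volume Green functions converge strongly at nonreal $z$.

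The criteria below are versions of those of Simon and Wolff.\cite{SimonWolff,AW} Let $\mu$ be the spectral measure of $\delta_0$, whose Stieltjes transform is $G_{00}=1/(h_0-z-\Sigma)$. The single-site average shows that the mean of $\mu$ over $h_0$ has a bounded density. Now consider a property of the energy that does not involve $h_0$, and that holds almost surely for each fixed $E$. By Fubini's theorem, it then holds almost surely for $\mu$-almost every $E$. In each criterion, the hypothesis is assumed to hold almost surely for each fixed $E$. Translation invariance extends the conclusion from $\delta_0$ to all sites.

(i) \emph{If $\im\Sigma(E+i\eta)$ does not tend to zero as $\eta\to0$, the spectrum is purely absolutely continuous.} The singular part of $\mu$ is carried by the energies where $\im G_{00}\to\infty$. Since $\im G_{00}\le1/\im\Sigma$, these have $\mu$-measure zero.

(ii) \emph{If $\|G'(E+i\eta)J_0\|\to\infty$, there are no eigenvalues.} An eigenvector $\delta_0+u$, with $u(0)=0$, gives an atom of $\mu$. It also satisfies $(H'-E)u=-J_0$, so that $\|G'J_0\|\le\|u\|$ at that atom, a contradiction.

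(iii) \emph{If $(H-E)\phi=\delta_0$ has a solution in the domain of $H$ with a given decay, the spectrum is pure point and all eigenfunctions have that decay.} By the single-site average, a fixed $E$ is almost surely not an eigenvalue of $H'$. Then $\phi(0)\ne0$, and $u=\phi/\phi(0)-\delta_0$ solves $(H'-E)u=-J_0$. These facts about $H'$ and $u$ do not involve $h_0$, so they hold for $\mu$-almost every $E$. At such an energy,
\begin{equation}
\Sigma(E+i\eta)=-J_0^Tu+i\eta\|u\|^2+o(\eta).
\end{equation}
If $h_0-E+J_0^Tu\ne0$, then $\im G_{00}\to0$, and such energies carry no $\mu$-weight. Otherwise $\delta_0+u$ is an eigenvector. So $\mu$ is pure point. Each of these eigenvalues is simple, since a degenerate one would also be an eigenvalue of $H'$.

\section{Joining step: Details}\label{app:join}

In this appendix, we prove Lemma 3. Write $W=W_\partial$, and write the matrix of removed bonds as $WYW$. Both ends of a removed bond are within $|x-y|$ of $\partial$, so $|Y_{xy}|\le|J_{xy}||x-y|^\beta$. Split $Y=Y_s+Y_l$ into bonds of length at most $R$ and longer ones. There are at most $2R^2$ short bonds, so $u=\|Y_s\|$ satisfies $\Ex u^2\le4b^2R^2$. The entries of $Y_l$ have standard deviations at most $v=bR^{\beta-\alpha}$.

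\emph{Short bonds}: Let $G_1$ be the Green function with only the short bonds restored. Put $A=WG_1W$ and $\tau=\|A\|_1$. By Eq.~(\ref{eq:apriori}), $\tau\le\frac12v^{-1/2}$ except with probability $Cv^\kappa$, whatever the hoppings are. The resolvent identity gives
\begin{equation}
G_1W=G_0W(1-Y_sA),\qquad G_1-G_0=-G_0W(Y_s-Y_sAY_s)WG_0 .
\end{equation}
With $\tilde P=PG_1W$ and $\tilde Q=WG_1Q$, we obtain
\begin{equation}
\|\tilde P\|_2\le(1+u\tau)p,\qquad\|\tilde Q\|_2\le(1+u\tau)q,\qquad\|P(G_1-G_0)Q\|_1\le u(1+u\tau)pq .
\end{equation}

\emph{Long bonds}: The matrix $A$ is real symmetric and invertible. We symmetrize in the Birman-Schwinger way, setting $K=|A|^{1/2}Y_l|A|^{1/2}$. Then $WGW=(A^{-1}+Y_l)^{-1}=|A|^{1/2}(\sgn A+K)^{-1}|A|^{1/2}$, so that
\begin{equation}
P(G-G_1)Q=-\tilde PY_l\tilde Q+\big(\tilde PY_l|A|^{1/2}\big)(\sgn A+K)^{-1}\big(|A|^{1/2}Y_l\tilde Q\big).\label{eq:born}
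\end{equation}
The entries of $Y_l$ are centered, independent up to symmetry, and independent of $G_1$. For fixed matrices $F,F'$, a direct computation gives
\begin{equation}
\Ex\|FY_lF'\|_2^2\le2v^2\|F\|_2^2\|F'\|_2^2,\qquad \Ex|\Tr FY_lF'|^2\le2v^2\|F\|_2^2\|F'\|_2^2 .\label{eq:var}
\end{equation}
We apply the first bound to $K$ and to the three other products containing $Y_l$ in Eq.~(\ref{eq:born}). Except with conditional probability $8v$, each of the four has Hilbert-Schmidt norm at most $v^{1/2}\|F\|_2\|F'\|_2$. Since $\||A|^{1/2}\|_2^2=\tau$, we get $\|K\|\le v^{1/2}\tau\le\frac12$ and $\|(\sgn A+K)^{-1}\|\le2$. Altogether,
\begin{equation}
\Delta\le\left[u(1+u\tau)+2v^{1/2}(1+u\tau)^2\right]pq,\qquad\tau\le\tfrac12v^{-1/2},\label{eq:join}
\end{equation}
except with probability $CR^{-\kappa}$, given all bonds of length at most $R$.

For (i), note that $u\le R^2$ except with probability $CR^{-2}$. So, for every $R$, we have $\Delta\le CR^Cpq$ except with probability $CR^{-\kappa}$. This is $\Delta\preceq pq$. For the trace, take $P=Q=1$ and use the second bound of Eq.~(\ref{eq:var}) on the first term of Eq.~(\ref{eq:born}). All other terms obey their bounds in trace norm as well.

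For (ii), choose $R$ large, and then $u_0$ so small that $u\le v^{1/2}$. The bracket in Eq.~(\ref{eq:join}) is then at most $6v^{1/2}$. $\square$

\section{Broadening step: Details}\label{app:trade}

In this appendix, we prove Lemma 4. A bar denotes the average over $V$ only. Write $\cG=\cG(i\eta)=(\hat{\mathcal H}+V-i\eta)^{-1}$ and $\nu=\nu(i\eta)$, where $\hat{\mathcal H}$ is independent of $V$. Define
\begin{equation}
m=\Tr\cG/L',\qquad F=\Tr1_B\im\cG,\qquad\zeta=i\eta+t\bar m,\qquad\hat\cG=(\hat{\mathcal H}-\zeta)^{-1}.
\end{equation}

\emph{Fluctuations}: We use two Gaussian inequalities. The Maurey-Pisier inequality\cite{Pisier} states that, for a smooth Lipschitz function $\Phi$ with values in a normed space, $\Ex\|\Phi(V)-\Ex\Phi\|\le\frac\pi2\Ex\|d\Phi(V)[V']\|$, where $V'$ is an independent copy of $V$. Chevet's inequality\cite{Vershynin} gives $\Ex\|P^TV'P\|\le C\sqrt{t/L'}\,\|P\|\|P\|_2$ for a fixed matrix $P$. For $\Phi=1_B\cG1_B$, the derivative is $-P^TV'P$ with $P=\cG1_B$. By Eq.~(\ref{eq:ward}), $\|P\|^2\le\nu/\eta$ and $\|P\|_2^2\le F/\eta$. Therefore
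\begin{equation}
\overline{\|1_B(\cG-\bar\cG)1_B\|}\le C\left(\bar\nu\,\frac{M\bar F}{L'\eta}\right)^{1/2}.\label{eq:fluct}
\end{equation}

\emph{The mean}: Gaussian integration by parts gives $\overline{V\cG}=-t\,\overline{m\cG}-(t/L')\overline{\cG^2}$. It follows that
\begin{equation}
\bar\cG-\hat\cG=t\,\hat\cG\;\overline{(m-\bar m+\cG/L')\,\cG}.
\end{equation}
The Gaussian Poincar\'e inequality and Eq.~(\ref{eq:ward}) give
\begin{equation}
\overline{|m-\bar m|^2}\le\frac{2t}{L'^3}\overline{\|\cG^2\|_2^2}\le\frac{2M\im\bar m}{(L'\eta)^2}.
\end{equation}
We now use Eq.~(\ref{eq:ward}) for both $1_B\hat\cG$ and $\cG1_B$. Since $\im\zeta=\eta(1+M\im\bar m)$ and $M\le L'\eta$,
\begin{equation}
\|1_B(\bar\cG-\hat\cG)1_B\|^2\le t^2\,\frac{\hat\nu(\zeta)}{\im\zeta}\,\frac{\bar\nu}{\eta}\,\frac{2(2M\im\bar m+1)}{(L'\eta)^2}\le4\,\hat\nu(\zeta)\,\bar\nu .\label{eq:mean}
\end{equation}
By the triangle inequality, $\bar\nu$ is at most $\hat\nu(\zeta)$ plus the two errors bounded in Eqs.~(\ref{eq:fluct}) and (\ref{eq:mean}). Both bounds are proportional to $\bar\nu^{1/2}$, and $\bar\nu\le1/\eta$ is finite. Hence
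\begin{equation}
\bar\nu\le C\left[\hat\nu(\zeta)+\frac{M\bar F}{L'\eta}\right].\label{eq:closed}
\end{equation}

\emph{Replacing $\zeta$ by $it$}: The resolvent identity and Eq.~(\ref{eq:ward}) give $\hat\nu(\zeta)\le\hat\nu(it)+[\chi\,\hat\nu(\zeta)\hat\nu(it)]^{1/2}$, where $\chi=|\zeta-it|^2/(t\im\zeta)$. Thus
\begin{equation}
\hat\nu(\zeta)\le(2+\chi)\,\hat\nu(it),\qquad\chi\le\frac{(1+|\bar m|)^2}{\im\bar m}.\label{eq:harnack}
\end{equation}

\emph{Probabilities}: The single-site average gives $\Ex\bar F\le CL$. Equations~(\ref{eq:ns}) and (\ref{eq:layer}), with $\|\cG\|\le1/\eta$, give $\Ex|\bar m|\le C\ln L'$. For $D=\eta1_{B'}$ we have $X=L'\eta\im m$. Lemma 2 and Jensen's inequality then give $\Ex e^{-L'\eta\im\bar m}\le e^{-cL'\eta}$, so that $\im\bar m\ge c/2$ except with probability $e^{-cL'^\theta/2}$. By Markov's inequality, the three bounds
\begin{equation}
\bar F\le L'^{\epsilon/4}L,\qquad|\bar m|\le L'^{\epsilon/4},\qquad\nu\le L'^{\epsilon/4}\bar\nu
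\end{equation}
hold except with probability $CL'^{-\kappa}$. Inserting them in Eqs.~(\ref{eq:closed}) and (\ref{eq:harnack}) proves Eq.~(\ref{eq:trade}) for large $L'$. Smaller $L'$ are covered by enlarging $C$. $\square$

\end{document}
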